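# Groups of Brouwer homeomorphisms act on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable group acting freely on the plane by orientation preserving homeomorphisms acts faithfully on the circle. The circle action has the same Euler class as the planar action, and each element has a fixed point on the circle. No regularity, properness or invariant measure is assumed. It follows that free planar actions satisfy the Milnor–Wood inequality, that amenable groups acting freely on the plane are locally indicable, and that lattices in higher rank simple Lie groups and the group of the Weeks manifold have no such action.

## Introduction

### Cyclic orders in Brouwer theory

A *Brouwer homeomorphism* is an orientation preserving homeomorphism of the plane without fixed point. Its orbits go to infinity, but it need not extend to a circle at infinity. Homotopy Brouwer theory provides a substitute for that circle. Given finitely many orbits, Handel [Han] arranges their half orbits in a cyclic order. This order underlies the classification of Brouwer mapping classes by Le Roux for three orbits [LR2] and by Bavard for four orbits [Bav]; see also Schuback [Sch]. Bavard refines it with a canonical family of lines that do not cross, the walls.

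These constructions concern a single homeomorphism. Our aim is to find a cyclic order at infinity for a whole group of Brouwer homeomorphisms. All homeomorphisms of the plane and of the circle in this text preserve the orientation.

### Free actions on the plane

A group acts *freely* on the plane if all its nontrivial elements are Brouwer homeomorphisms. On the line, Hölder's theorem says that groups acting freely are abelian. The plane has many more examples: surface groups, the affine group of the line, or the lift of a discrete subgroup of $SL(2,\mathbb R)$ without parabolic elements to the universal cover of $\mathbb R^2-\{0\}$.

Calegari [Cal] proposed to study when a group acting on the plane also acts faithfully on the circle. He proved that this holds for countable groups of $C^1$ diffeomorphisms with a bounded orbit. He also showed that it fails for general torsion-free groups, and that the Euler class of planar actions is unbounded. Le Roux [LR1] asked which obstructions, apart from torsion, prevent a group from acting freely. He found obstructions for some groups containing the Klein bottle group.

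### An action on the circle

We solve Calegari's problem for all free actions.

**Theorem 2.1.** *Let $G$ be a countable group acting freely on the plane. Then $G$ has a faithful action on the circle with the same Euler class, in which every element has a fixed point.*

Circular orderability can be tested on finitely generated subgroups, so every group acting freely on the plane is circularly orderable. Section 2.4 gives consequences for the Euler class, for left-orderability, for lattices and for flows on 3-manifolds.

The converse is false: [LR1] contains a left-orderable group with no free planar action. We prove that $G$ itself is left-orderable only under additional hypotheses (Corollary 2.8).

### Crossings

An order can be read at infinity from long continua that do not cross their translates. If there are no such continua, we collapse the short ones and obtain an action in which every arc crosses one of its translates. However, a rectangle cannot cross its translates both horizontally and vertically, because this would create a fixed point. Together these two facts force the closure of the group to be a Lie group acting properly, and that case is elementary.

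Several ingredients have earlier sources.

- Lemma 1.2 uses the fixed point argument known as stretching along paths [PZ].
- The parity definition of crossing is modelled on pseudo-disks [BPR].
- The exchange argument of Section 4.1 is the one used for balls in planar graphs [CEV].
- The bound on alternations in Section 3.2 is the usual Davenport–Schinzel argument. Prime ends are used to order planar groups in [Man].
- The alternative proved in Section 6 is the convergence property of Gehring and Martin [GM].

Section 1 collects the tools and Section 2 states the results. Sections 3 to 7 contain the proofs.

## 1. First tools

### 1.1 Brouwer homeomorphisms

We use three classical facts about a Brouwer homeomorphism $g$ (see [Gui]).

**(B1)** Every half orbit tends to infinity. Thus $g$ has infinite order, and no nonempty bounded set $X$ satisfies $gX\subset X$.

**(B2)** Every point $x$ is joined to $gx$ by a *translation arc* $\delta$. The concatenation of the arcs $g^k\delta$, $k\in\mathbb Z$, is an injective path.

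**(B3)** Every point lies on a *Brouwer line*. This is a properly embedded line, disjoint from its image, such that $g$ maps one of its closed sides into itself and $g^{-1}$ maps the other one into itself.

### 1.2 Plane topology

A *continuum* is a nonempty compact connected set. Limits of compact sets are Hausdorff limits. Once an ultrafilter is fixed, "for most $i$" means for all $i$ in a set of the ultrafilter.

The *filling* $\widehat K$ of a plane continuum $K$ is the union of $K$ and its relatively compact complementary components. Fillings of disjoint continua are disjoint or nested. A compact plane set with connected complement has arbitrarily small neighborhoods that are finite disjoint unions of closed disks. If a compact subset of the sphere separates two points, then one of its components does.

A *quadrilateral* is a closed disk in the plane with a parametrization by $[0,1]^2$. An arc in it is *horizontal* if it joins the left and right sides, and *vertical* if it joins the bottom and top sides. We use the following fact, and the one obtained by exchanging the two directions.

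**(Q)** A compact subset of a quadrilateral meets every vertical arc if and only if it contains a continuum joining the left and right sides.

We give $S^2=\mathbb R^2\cup\{\infty\}$ its round metric and denote open balls by $B(x,\varepsilon)$. An *annulus* is the open region between two concentric circles of $S^2$. An arc *traverses* it if it joins the two circles and its interior lies in the annulus.

Finally we need Moore's theorem [Dav, §25]. Suppose that the classes of a closed equivalence relation on $S^2$ are continua with nonempty connected complements. Then the quotient is a sphere, and the quotient map is a uniform limit of homeomorphisms.

### 1.3 Lifts at infinity

From now on, $G$ is a nontrivial countable group acting freely on $\mathbb R^2=\mathbb C$. For each $g\ne1$, choose a homeomorphism $\psi_g$ fixing $0$ which sends a Brouwer line of $g$ through $0$ to the vertical axis. We require that $\psi_g g\psi_g^{-1}$ map the closed right half plane into itself.

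After conjugating by a radial homeomorphism, we may assume that each $\psi\in G\cup\{\psi_g\}_{g\neq 1}$ satisfies
$$\big|\,|\psi(z)|-|z|\,\big|\le 1\quad\text{for }|z|\text{ large enough.}\tag{1}$$
To see this, enumerate these maps. Choose increasing radii $R_j\to\infty$ such that the first $j$ maps and their inverses send the disk of radius $R_j$ into the disk of radius $R_{j+1}$. Then send $R_j$ to $j/2$.

Let $E=\mathbb R\times(0,\infty)$, with coordinates $(\theta,r)$. It is a topological plane. Let $\pi(\theta,r)=re^{i\theta}$ be the covering map onto $\mathbb C-\{0\}$, and put $T(\theta,r)=(\theta+2\pi,r)$.

The *height* of a subset of $E$, or of $\mathbb C$, is the oscillation of $r$, or of $|z|$, on it. The *width* of a subset of $E$ is the oscillation of $\theta$. A property holds for sets that are *far enough* if, for some $\rho$, it holds for sets contained in $\{r\ge\rho\}$.

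For $g\in G$, choose a homeomorphism $g^0$ that fixes $0$ and agrees with $g$ near infinity, with $1^0=\mathrm{Id}$. The germs at $r=\infty$ of the lifts of the maps $g^0$ form a central extension
$$1\to\langle T\rangle\to\widetilde G\to G\to1 .$$
Its class in $H^2(G;\mathbb Z)$ is the *Euler class* of the action. We represent each $f\in\widetilde G$ by the corresponding homeomorphism of $E$, which commutes with $T$. The equality $(ff')(z)=f(f'(z))$ holds when $z$ is far enough. An element $f\neq1$ fixes no point that is far enough.

**Definition.** The action is *circular* if $\widetilde G$ has a left-invariant total order such that $T>1$ and every $g\in G$ has a lift $f$ with
$$T^{-1}<f^k<T\quad\text{for all }k\in\mathbb Z .$$

### 1.4 Crossing continua

Two paths in a plane, each avoiding the endpoints of the other, have an intersection number modulo 2. It is additive under subdivision and invariant under homotopies, as long as this condition on the endpoints is preserved.

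Let $K,L$ be continua in $E$, and let $p,p'\in\widehat K-\widehat L$ and $q,q'\in\widehat L-\widehat K$. Join $p$ to $p'$ in a disk neighborhood of $\widehat K$ that avoids $q,q'$. Join $q$ to $q'$ in a disk neighborhood of $\widehat L$ that avoids $p,p'$. The intersection number of these paths depends only on $K$, $L$ and the four points.

**Definition.** The continua $K$ and $L$ *cross* if this number is odd for some choice of $p,p',q,q'$.

**Lemma 1.1.**

1. *In the definition, one may require $p,p'\in K$ and $q,q'\in L$.*
2. *Let $\gamma_1,\dots,\gamma_4$ be disjoint proper rays of $E$, in this cyclic order at infinity. Suppose that $\gamma_1,\gamma_3$ start on $K$ and avoid $L$, and that $\gamma_2,\gamma_4$ start on $L$ and avoid $K$. Then $K$ and $L$ cross.*
3. *Let continua $K_i,L_i$ converge along an ultrafilter to continua $K,L$ that cross. Then $K_i\cap L_i\ne\emptyset$ for most $i$. If $K_i,L_i$ are arcs, every neighborhood of $\widehat K\cap\widehat L$ contains a quadrilateral such that, for most $i$, $K_i$ contains a horizontal arc of it and $L_i$ contains a vertical arc of it.*

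In particular, disjoint continua do not cross.

*Proof.* (1) Follow a path from $p$ towards infinity in the complement of $\widehat L$, until it first meets $K$. This path lies in $\widehat K-\widehat L$, so moving $p$ along it does not change the intersection number. The other points are treated in the same way.

(2) Join the origins of $\gamma_1,\gamma_3$ near $K$, and those of $\gamma_2,\gamma_4$ near $L$. We obtain two proper paths whose ends alternate. Their intersection number is odd, and the rays do not contribute to it.

(3) Choose the four points as in (1). For most $i$, we can compute the intersection number with paths arbitrarily close to $K_i$ and $L_i$, whose endpoints are near these four points. Hence $K_i$ meets $L_i$. If $K_i,L_i$ are arcs, we can take these paths to be subarcs $a_i,b_i$.

The set $\widehat K\cap\widehat L$ has connected complement. Choose a small neighborhood $N$ of it that avoids the four points and is a finite disjoint union of closed disks. The compact sets $\widehat K\cap\partial N$ and $\widehat L\cap\partial N$ are disjoint. On each circle of $\partial N$ meeting both, cover them by the interiors of finitely many disjoint closed intervals, each meeting only one of the two sets.

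For most $i$, the set $a_i\cap b_i$ lies in the interior of $N$. By additivity, some disk of $N$ contains a subarc of $a_i$ and a subarc of $b_i$, with endpoints on its boundary, whose intersection number is odd. Their endpoints alternate, so they lie in four distinct intervals. Take the two intervals met by the subarc of $a_i$ as left and right sides. There are finitely many possible choices, so one of them works for most $i$. ∎

### 1.5 Loose quadrilaterals

**Definition.** A quadrilateral $P\subset\mathbb R^2$ is *horizontally self-crossing* if there is $g\in G$ such that $a\cap g(b)\ne\emptyset$ for all horizontal arcs $a,b$ of $P$. Otherwise $P$ is *loose*. We define *vertically self-crossing* in the same way, with vertical arcs.

These properties are preserved by $G$.

**Lemma 1.2.** *A vertically self-crossing quadrilateral is loose.*

*Proof.* Suppose that $P$ is horizontally self-crossing through $g$ and vertically self-crossing through $h$. Let $a$ be a horizontal arc. The arc $g^{-1}a$ meets every horizontal arc, so by (Q) it contains a vertical arc. Similarly, the image of a vertical arc under $h^{-1}$ contains a horizontal arc. Thus $w=h^{-1}g^{-1}$ sends a subarc of every horizontal arc onto a horizontal arc.

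Let $(x,y)$ be the coordinates of $P$. By the intermediate value theorem, the compact set
$$\{z\in P\cap w^{-1}P:\ x(wz)=x(z)\}$$
meets every horizontal arc. It therefore contains a continuum joining the bottom and the top. The function $y(wz)-y(z)$ is nonnegative at the bottom and nonpositive at the top, so it vanishes on this continuum. Hence $w$ has a fixed point, and $gh=1$.

The same argument applies with $h^{-1}$ in place of $h$. Thus $h^2=1$, and so $h=1$. This is impossible, since $P$ has two disjoint vertical arcs. ∎

## 2. Description of the results

We prove the theorem of the introduction in the following form.

**Theorem 2.1.** *Every free action of a countable group $G$ on the plane is circular. Consequently, $G$ has a faithful action on the circle with the same Euler class, in which every element has a fixed point.*

### 2.1 From long continua to orders (Section 3)

**Proposition 2.2.** *Let $(K_n)$ be a sequence of continua in $E$ such that $\min_{K_n}r$ and the height of $K_n$ tend to infinity. Suppose that for each $f\in\widetilde G$, the continua $K_n$ and $fK_n$ do not cross when $n$ is large. Then the action is circular.*

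### 2.2 Uncrossed families and reduced actions (Section 4)

**Definition.** A $G$-invariant family $\mathcal K$ of plane continua is *uncrossed* if there are numbers $N,\rho_0>0$ and a $T$-invariant family $\widetilde{\mathcal K}$ of continua in $\{r\ge\rho_0\}\subset E$ with the following properties.

- **(U1)** The members of both families have height at most $N$. For each $\rho$, the members of $\widetilde{\mathcal K}$ contained in $\{r\le\rho\}$ have uniformly bounded width.
- **(U2)** Every member of $\mathcal K$ that is far enough is the projection of a member of $\widetilde{\mathcal K}$.
- **(U3)** Each $f\in\widetilde G$ sends the members of $\widetilde{\mathcal K}$ that are far enough, depending on $f$, to members of $\widetilde{\mathcal K}$.
- **(U4)** No two members of $\widetilde{\mathcal K}$ cross.

The *chain classes* of $\mathcal K$ are the classes of the equivalence relation generated by belonging to a common member. A set is *free* if it is disjoint from its images under all nontrivial elements of $G$.

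**Proposition 2.3.** *If the action is not circular, the chain classes of an uncrossed family are bounded and free.*

An action is *reduced* if every free continuum is a point.

**Proposition 2.4.** *If $G$ has a free action that is not circular, then it has a reduced free action that is not circular.*

### 2.3 Quadrilaterals and compactness (Sections 5 and 6)

We say that an annulus $\mathbb A$ *separates* two sets if they lie in different components of $S^2-\mathbb A$.

**Proposition 2.5.** *Suppose that the action is reduced and not circular. For each annulus $\mathbb A$, there is an integer $M(\mathbb A)$ such that the following hold for every family of pairwise disjoint quadrilaterals.*

1. *If $\mathbb A$ separates the left and right sides of each quadrilateral, at most $M(\mathbb A)$ of them are loose.*
2. *If $\mathbb A$ separates the bottom and top sides of each quadrilateral, all but at most $M(\mathbb A)$ of them are loose.*

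**Proposition 2.6.** *Suppose that the conclusion of Proposition 2.5 holds. Then the closure of $G$ in $\mathrm{Homeo}(S^2)$ is locally compact and acts properly on the plane.*

### 2.4 Consequences (Section 7)

**Corollary 2.7.** *Let $\Sigma$ be a closed oriented surface of genus $\gamma\ge1$. Suppose that $\pi_1\Sigma$ acts on the plane through a quotient which acts freely. Then its Euler number $e$ satisfies $|e|\le2\gamma-2$.*

Fuchsian groups attain this bound. Without freeness, the Euler number is unbounded even for the torus [Cal].

**Corollary 2.8.** *A countable group acting freely on the plane is left-orderable in each of the following cases:*

1. *it has no nonabelian free subgroup;*
2. *the Euler class vanishes, for instance when each element is at bounded distance from the identity.*

*If the group is amenable, it is locally indicable: each nontrivial finitely generated subgroup maps onto $\mathbb Z$.*

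**Corollary 2.9.** *The following groups do not act freely on the plane: the fundamental group of the Weeks manifold, and lattices in connected simple Lie groups with finite center and real rank at least two.*

A flow on a 3-manifold is *product covered* if its lift to the universal cover is conjugate to a translation flow of $\mathbb R^3$.

**Corollary 2.10.** *If an orientable 3-manifold has a product covered flow without periodic orbit, its fundamental group acts faithfully on the circle. In particular, any product covered flow on the Weeks manifold has a periodic orbit.*

## 3. From long continua to orders

### 3.1 A bound on winding

**Lemma 3.1.** *Let $g\ne1$. There are a lift $f_g\in\widetilde G$ of $g$ and a number $\rho_g$, with $g^0=g$ on $\{|z|\geq\rho_g\}$, such that the following holds. Call a continuum $K\subset\{r\ge\rho_g\}$ $g$-simple if it does not cross $f_gK$.*

1. *For each $\rho$, the $g$-simple continua in $\{r\le\rho\}$ have uniformly bounded width.*
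2. *If $K$ and $K'$ are $g$-simple, then $K$ does not meet both $K'$ and $T^6K'$.*

*Proof.* Let $\delta$ be a translation arc from $0$ to $g(0)$. Removing $0$ from $\bigcup_k g^k\delta$ leaves a forward and a backward half path. Both are unbounded, although they need not be proper. Number their lifts $\Lambda_i$, $i\in\mathbb Z$, in the order in which they leave $r=0$, with even indices for the forward half. Thus $T\Lambda_i=\Lambda_{i+2}$.

The homeomorphism $g:\mathbb C-g^{-1}\delta\to\mathbb C-\delta$ lifts to the set $E_0=\pi^{-1}(\mathbb C-g^{-1}\delta)$. Choose the lift $f$ that sends $\Lambda_0$ into itself. It commutes with $T$.

Consider an arc from $\delta$ to $g^{-2}\delta$ running closely along one side of the translation path, namely the side for which its lift joins $\Lambda_0$ to $\Lambda_1$. Since $g$ preserves the orientation, the image arc runs along the same side. Its lift from $\Lambda_0$ therefore also ends on $\Lambda_1$. It follows that
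$$f(\Lambda_i\cap E_0)\subset\Lambda_i\quad\text{for every }i.$$
Along $\Lambda_i$, the map $f$ moves points away from the initial end when $i$ is even, and towards it when $i$ is odd.

Let $f_g$ be the germ of $f$. Take $\rho_g$ so large that $\{r\ge\rho_g\}\subset E_0$ and $g^0=g$ on $\{|z|\ge\rho_g\}$.

Let $K$ be $g$-simple. We have $fK\cap\Lambda_i=f(K\cap\Lambda_i)$. Suppose that $K$ meets $\Lambda_i$. If $i$ is even, the initial part of $\Lambda_i$ up to its first point on $K$ avoids $fK$. If $i$ is odd, the initial part up to its first point on $fK$ avoids $K$. These initial parts are proper rays of $E$. By Lemma 1.1(2), $K$ cannot meet four consecutive $\Lambda_i$.

Now suppose that $K\subset\{r\le\rho\}$, and let $\lambda_i$ be the initial part of $\Lambda_i$ up to its first point with $r=\rho+1$. The $\lambda_i$ cut $\{r\le\rho+1\}$ into consecutive regions. Since $K$ is connected, it lies strictly between $\lambda_{2j}$ and $\lambda_{2j+6}$ for some $j$.

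These regions are $T$-translates of one another, and their intersections with $\{r\ge\rho_g\}$ have finite width. This proves (1). Taking the same $\rho$ for $K$ and $K'$ proves (2), since $T^6$ shifts the indices by 12. ∎

### 3.2 Proof of Proposition 2.2

A *band* is a set $\{a\le r\le b\}\subset E$. A *probe* is a ray contained in a band along which $\theta\to-\infty$. We say that $K$ *shows against* $L$ in a band if some probe in this band starts on $K$ and avoids $L$. The band is *ambiguous* for the pair if each set shows against the other.

**Choice of bands.** Given $f,f'\in\widetilde G$, the continua $fK_n$ and $f'K_n$ do not cross for large $n$. By Lemma 1.1(2), they do not have four disjoint ambiguous bands.

The heights of the $K_n$ tend to infinity and $\widetilde G$ is countable. A diagonal argument therefore gives numbers $r_n\to\infty$ such that the bands
$$\mathcal B_n^c=\{|r-r_n|\le c\}$$
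have the following property. For all $c,f,f'$ and all large $n$, the continuum $K_n$ has points above and below $\mathcal B_n^c$, and this band is not ambiguous for $fK_n,f'K_n$.

**A preorder.** Fix a nonprincipal ultrafilter on $\mathbb N$. Write $f\prec f'$ if there is $c$ such that $fK_n$ shows against $f'K_n$ in $\mathcal B_n^c$ for most $n$. This relation is asymmetric. It is left-invariant, because by (1) each element of $\widetilde G$ sends probes of $\mathcal B_n^c$ to probes of $\mathcal B_n^{c+1}$ for large $n$.

Suppose that $f\prec f'$, and let $f''$ be any element. Consider a probe that starts on $fK_n$ and avoids $f'K_n$. Either it avoids $f''K_n$, or it has a subray starting on $f''K_n$. Hence $f\prec f''$ or $f''\prec f'$.

Thus $\prec$ is the strict part of a left-invariant total preorder. Let $H$ be the subgroup of elements equivalent to $1$. Let $z_n$ be the leftmost point of $K_n$ on the line $r=r_n$, and let $\gamma_n$ be the horizontal probe starting at $z_n$. This probe shows that $1\prec T$.

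**An order on $H$.** Let $f\in H$. For every $c$ and most $n$:
$$\text{a probe in }\mathcal B_n^c\text{ meets }K_n\text{ if and only if it meets }fK_n.\tag{2}$$
Apply this to $f\gamma_n$ and its subrays. For most $n$, the probe $f\gamma_n$ meets $K_n$ exactly at its origin $fz_n$. These origins are distinct for distinct elements $f$, when $n$ is large.

For $c\ge2$, let $W_n^c$ be the component of $\operatorname{Int}\mathcal B_n^c-K_n$ containing the points with $\theta$ very negative. It is simply connected, because $K_n$ is connected and leaves the band. It contains a left half band, which defines a prime end $\xi$.

The probe $f\gamma_n$ is a crosscut of $W_n^c$ from $\xi$ to a prime end $\zeta_f$. Distinct elements give distinct prime ends, since the landing points differ. Cutting the oriented circle of prime ends at $\xi$ therefore orders any given finite subset of $H$, for most $n$.

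The order of $f$ and $f'$ can be read from the orientation of a tripod in $W_n^c$ whose legs end like $\gamma_n$ at infinity, like $f\gamma_n$ at $fz_n$, and like $f'\gamma_n$ at $f'z_n$. Hence it does not depend on $c$.

If $s\in H$, then (2) implies that $s(W_n^c)\subset W_n^{c+1}$ for most $n$. The map $s$ preserves the orientation and sends a tripod for $f,f'$ to a tripod for $sf,sf'$. The limit of these orders along the ultrafilter is thus a left-invariant order on $H$.

Declare $f\in\widetilde G$ positive if $1\prec f$, or if $f$ is a positive element of $H$. This defines a left-invariant total order on $\widetilde G$ that refines $\prec$.

**Comparison with $T$.** Let $g\ne1$. Lift $\psi_g$ to a homeomorphism of $E$, and write this lift as $(\theta',r')$. Let $f$ be the lift of $g$ which, near infinity, maps the sector $|\theta'|\le\pi/2$ into itself.

For each $k\ge0$, near infinity, $f^k$ changes $\theta'$ by at most $\pi/2$ on the rays $\theta'\in2\pi\mathbb Z$. It therefore changes $\theta'$ by less than $3\pi$ at all points that are far enough. The same bound follows for $f^{-k}$.

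For large $n$, the oscillation of $\theta'$ on $K_n$ is less than $14\pi$. Otherwise $K_n$ would meet both $K'$ and $T^6K'$, where $K'\subset\{r\ge\rho_g\}$ is an arc in a ray $\theta'\in\pi/2+2\pi\mathbb Z$. This arc projects into a Brouwer line of $g$, so it is disjoint from $f_gK'$. Both $K_n$ and $K'$ are then $g$-simple, contrary to Lemma 3.1(2).

Fix $k$. For large $n$, the ranges of $\theta'$ on $T^{-9}K_n$, $f^kK_n$ and $T^9K_n$ are disjoint and occur in this order. The line $r'=r_n$ lies in $\mathcal B_n^1$ by (1), and meets all three continua. Probes in this line give
$$T^{-9}\prec f^k\prec T^9 .$$
This holds for all $k$. Since $T$ is central, $f^k\ge T$ would imply $f^{9k}\ge T^9$, and similarly for $T^{-1}$. Hence $T^{-1}<f^k<T$ for all $k$. ∎

## 4. Uncrossed families and reduced actions

### 4.1 Proof of Proposition 2.3

Let $\mathcal K$ be uncrossed. A *link* is either a point of $E$ or the filling of a member of $\widetilde{\mathcal K}$. A *chain of length $m$* is a sequence
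$$z_0,L_1,z_1,\dots,L_m,z_m,$$
where $L_i$ is a link containing $z_{i-1}$ and $z_i$.

Let $B_m(x)$ be the set of ends of chains of length $m$ starting at $x$. These sets are connected and increase with $m$. By (U1), they are relatively compact in $E$.

**Claim.** *For all $x,y,m$, the continua $\overline{B_m(x)}$ and $\overline{B_m(y)}$ do not cross.*

*Proof of the claim.* Suppose that they cross. By Lemma 1.1(1) and a small perturbation, we may take $p,p'\in B_m(x)-B_m(y)$ and $q,q'\in B_m(y)-B_m(x)$.

Consider a chain $(z_i,L_i)$ of length $m$ from $x$ to $p$, and a chain $(w_j,L'_j)$ of length $m$ from $y$ to $q$. Suppose that $z_i\in L'_j$. Switching chains at $z_i$ gives a chain of length $j+m-i$ from $y$ to $p$, and a chain of length $i+1+m-j$ from $x$ to $q$. Both lengths must exceed $m$. Thus $i<j<i+1$, which is impossible. So no $z_i$ belongs to any $L'_j$, and by symmetry no $w_j$ belongs to any $L_i$.

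Join $z_{i-1}$ to $z_i$ very near $L_i$, and $w_{j-1}$ to $w_j$ very near $L'_j$. By (U4), each path of the first kind has even intersection number with each path of the second kind. The same holds with $p'$ in place of $p$, or $q'$ in place of $q$.

Concatenating, we obtain a path from $p$ to $p'$ through $x$ and a path from $q$ to $q'$ through $y$, with even intersection number. This is a contradiction. ∎

Suppose that some chain class of $\mathcal K$ is unbounded. For large $n$, choose a point of it with modulus $s_n\ge3n$, and lift it to $x_n\in E$. Some chain of members of $\mathcal K$ starting at this point leaves the region $\big||z|-s_n\big|<n$. By (U1) and (U2), its part up to the first exit lifts to a chain starting at $x_n$.

Let $m$ be the least integer such that $B_m(x_n)$ is not contained in $\{|r-s_n|<n\}$, and put $K_n=\overline{B_m(x_n)}$. This continuum has height at least $n$ and lies in $\{r\ge2n-N\}$.

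Fix $f\in\widetilde G$. For large $n$, property (U3) for $f$ and $f^{-1}$ gives $fB_j(x_n)=B_j(fx_n)$, by induction on $j\le m$. By the claim, $K_n$ and $fK_n$ do not cross. Proposition 2.2 then shows that the action is circular, contrary to the hypothesis.

Hence the chain classes are bounded. They are permuted by $G$, so (B1) implies that they are free. ∎

### 4.2 Proof of Proposition 2.4

Assume that the action is not circular. Fix $h\ne1$ in $G$ and $\rho_0>\max(\rho_h,|h(0)|)$.

**Free continua.** As observed in [LR1], the filling of a free continuum is free, since (B1) prevents it from being nested with one of its images. In particular, a free continuum in $\{|z|\ge\rho_0\}$ cannot surround $0$: its filling would contain both $0$ and $h(0)$.

Such a continuum therefore lifts homeomorphically to $E$, and its lifts are disjoint and $h$-simple. For each $f\ne1$ in $\widetilde G$, the lifts that are far enough are disjoint from their images under $f$.

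Free continua have uniformly bounded height. Otherwise we could find free subcontinua in $\{|z|\ge n\}$ of height at least $n$, and their lifts would satisfy Proposition 2.2. Let $N$ be a bound.

**A maximal partition.** Consider the $G$-invariant equivalence relations on the plane such that:

- every class is free;
- any two points of a class lie in a continuum contained in that class.

Equality is such a relation, and an increasing union of such relations is another one. By Zorn's lemma there is a maximal one, $\sim$. Its classes have height at most $N$.

Let $P\subset\{|z|\ge\rho_0\}$ be a class. Two points of $\pi^{-1}P$ belong to the same *lifted class* if they lie in a common lift of a continuum in $P$. Each lifted class projects onto $P$. By Lemma 3.1(1), the lifted classes in $\{r\le\rho\}$ have uniformly bounded width.

Let $\mathcal K$ consist of the limits of closures of classes, and let $\widetilde{\mathcal K}$ consist of the limits of closures of lifted classes. Properties (U1), (U2) and (U3) follow from the bounds above and from invariance.

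Two distinct members of $\widetilde{\mathcal K}$ are limits of distinct lifted classes. Each lifted class can be approximated by continua contained in it. Hence the two members are limits of disjoint continua, and they do not cross by Lemma 1.1(3). No continuum crosses itself. Thus $\mathcal K$ is uncrossed.

By Proposition 2.3, the chain classes of $\mathcal K$ are free. By maximality, they are the classes of $\sim$. Every member of $\mathcal K$ is therefore contained in a class. It follows that the classes are compact and that $\sim$ is closed.

The fillings of the classes are free, and any two are disjoint or nested. Belonging to a common filling is thus another relation of the type considered above. By maximality, every class equals its filling.

**The quotient.** Add $\{\infty\}$ as a class. The relation remains closed, because the heights are bounded. By Moore's theorem, $\mathbb R^2/\!\sim$ is a plane, and the quotient map $q$ is proper and of degree one for a suitable orientation. The group $G$ acts freely on this plane and preserves its orientation.

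The map $q$ induces an isomorphism between the fundamental groups of the ends. Choose a lift $\tilde q$ near infinity. The equation $\tilde qf=f'\tilde q$ identifies the two central extensions of $G$. Hence the quotient action is not circular.

Finally, suppose that the quotient contains a free continuum $A$ with more than one point. Then $q^{-1}A$ is a free continuum. Merging the classes inside each of its translates strictly enlarges $\sim$, which is impossible. The quotient action is therefore reduced. ∎

## 5. Counting loose quadrilaterals

In this section, the action is reduced and not circular.

### 5.1 A finite set of tests

A *test* for an annulus $\mathbb A$ is a pair $(\varphi,g)$, where $g\in G$ and $\varphi:[0,1]^2\to\mathbb A\cap g\mathbb A$ is continuous. We do not require $\varphi$ to be injective. The test *catches* an arc $\alpha$ if:

- $\varphi^{-1}(\alpha)$ contains a continuum joining the left and right sides;
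- $\varphi^{-1}(g\alpha)$ contains a continuum joining the bottom and top sides.

**Lemma 5.1.** *Every annulus has a finite set of tests such that each traversing arc is caught by one of them.*

*Proof.* Suppose that this fails for $\mathbb A$. For each finite set $i$ of tests, choose a traversing arc $\alpha_i$ caught by none of them. Fix an ultrafilter on these indices such that each test belongs to most $i$.

Choose a small closed round disk $D\subset\mathbb A-\{\infty\}$ centered on $\lim\alpha_i$. Passing to subarcs, we may assume that $\alpha_i\subset D$ and that $\alpha=\lim\alpha_i$ is not a point. Each test still fails to catch $\alpha_i$ for most $i$.

Let $\mathcal K$ be the family of limits $\lim g\alpha_i'$, where $g\in G$ is fixed and $\alpha_i'$ is a subarc of $\alpha_i$. Let $\mathcal L$ be the family of limits of lifts of such arcs, in the cases where the lifts exist and stay in a compact subset of $E$.

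**Claim.** *No two members of $\mathcal L$ cross.*

*Proof of the claim.* Let $K,L\in\mathcal L$ come from elements $g_1,g_2$. Since $\pi$ is open, the boundary of the compact set $\pi\widehat K$ lies in $\pi K\subset g_1D$. Hence $\pi\widehat K\subset g_1D$. Similarly, $\pi\widehat L\subset g_2D$.

If $K$ and $L$ cross, Lemma 1.1(3) gives a quadrilateral $\chi:[0,1]^2\to E$ that projects into $g_1\mathbb A\cap g_2\mathbb A$. The test $(g_1^{-1}\pi\chi,\ g_1^{-1}g_2)$ then catches most $\alpha_i$, a contradiction. ∎

Each $f\in\widetilde G$ sends the members of $\mathcal L$ that are far enough to members of $\mathcal L$. Fix $h\neq1$ and $\rho_0>\rho_h$. By the claim, the members of $\mathcal L$ in $\{r\ge\rho_0\}$ are $h$-simple. Those in $\{\rho_0\le r\le\rho\}$ thus have width at most some number $w(\rho)$.

Suppose that arcs $g\alpha_i'$ lie in $\{\rho_0\le|z|\le\rho\}$. For most $i$, their lifts have width at most $w(\rho)+1$. Otherwise, take subarcs of width exactly $w(\rho)+1$ and move them into a compact set by powers of $T$. Their limit would be a member of $\mathcal L$ that is too wide.

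Consequently, every member of $\mathcal K$ that is far enough is the projection of a member of $\mathcal L$.

The heights of the members of $\mathcal K$ are bounded. Otherwise, passing to subarcs and lifting would give members of $\mathcal L$ in $\{r\ge n\}$ with height at least $n$. By the claim, they would satisfy Proposition 2.2.

Thus $\mathcal K$ is uncrossed, with $\widetilde{\mathcal K}$ consisting of the members of $\mathcal L$ in $\{r\ge\rho_0\}$. By Proposition 2.3, the continuum $\alpha\in\mathcal K$ is free. This is impossible in a reduced action. ∎

### 5.2 Proof of Proposition 2.5

Let $M(\mathbb A)$ be four times the number of tests given by Lemma 5.1. Let $P$ be a quadrilateral whose left and right sides are separated by $\mathbb A$.

**Claim.** *There is a component $O$ of $P\cap\mathbb A$ such that every horizontal arc of $P$ has a subarc that traverses $\mathbb A$ with interior in $O$.*

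*Proof of the claim.* Let $t:S^2\to[0,1]$ be continuous, equal to $0$ and $1$ on the two components of $S^2-\mathbb A$, and strictly between these values on $\mathbb A$. For a component $O$, define a map $P\to\mathbb R/\mathbb Z$ by $t$ on $O$ and by $0$ elsewhere. It is continuous, so it lifts to a real function on the disk $P$.

This function is constant on the left side and on the right side. Its variation along a horizontal arc is therefore independent of the arc. This variation counts, with signs, the traversing subarcs with interior in $O$. The sum of these counts over all $O$ is $\pm1$, so one of them is nonzero. ∎

Consider $M(\mathbb A)+1$ disjoint quadrilaterals $P_j$ as in statement (1). Let $O_j$ be given by the claim, and choose a traversing arc $\beta_j$ with interior in $O_j$. Five of these arcs are caught by the same test $(\varphi,g)$. Keep these five, with their cyclic order in $\mathbb A$.

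Call $j$ *bad* if there is a traversing arc $c_j$ with interior in $O_j$ such that $\varphi^{-1}(c_j)$ contains no continuum joining the left and right sides.

Suppose that $j,j'$ are bad and not adjacent. Choose $k,k'$ separating them in the cyclic order. The connected sets $O_j,O_{j'}$ avoid $\beta_k\cup\beta_{k'}$. Hence $c_j\cup c_{j'}$ separates $\beta_k$ from $\beta_{k'}$ in $\mathbb A$.

On the other hand, $c_j$ and $c_{j'}$ are disjoint. By (Q), some vertical arc of the square avoids $\varphi^{-1}(c_j\cup c_{j'})$. This arc meets both $\varphi^{-1}(\beta_k)$ and $\varphi^{-1}(\beta_{k'})$. Its image under $\varphi$ contradicts the separation.

So at most two indices are bad. The same argument applies to $g^{-1}\varphi$ in the vertical direction, and excludes at most two further indices. For a remaining index $j$, the test catches every horizontal arc of $P_j$. If $a,b$ are two such arcs, then $\varphi^{-1}(a)$ meets $\varphi^{-1}(gb)$. Thus $a\cap gb\neq\emptyset$, and $P_j$ is not loose. This proves (1).

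For (2), exchange the two directions in (1). All but at most $M(\mathbb A)$ quadrilaterals are vertically self-crossing, and these are loose by Lemma 1.2. ∎

## 6. Compactness

In this section we assume the conclusion of Proposition 2.5. Distances are spherical.

### 6.1 Annuli are not pinched along continua

**Lemma 6.1.** *Let $x\in S^2$, $\delta>0$ and $0<\varepsilon<1$. There is $\eta>0$ with the following property. If $g\in G$ and $A$ is a continuum with $\operatorname{diam}A\ge\delta$ and $gA\subset B(x,\varepsilon)$, then*
$$gB(a,\eta)\subset B(x,2\varepsilon)\quad\text{for some }a\in A.$$

*Proof.* Suppose that $(g_n,A_n)$ is a counterexample for $\eta=1/n$. We may assume that $A_n$ converges to a continuum, which is infinite. Choose distinct points $p_1,p_2,\dots$ in it. After extraction, $g_n(p_k)$ converges to a point $z_k$ for each $k$. Let $z$ be a cluster value of $(z_k)$.

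**Constants.** Choose a closed annulus $L$ centered at $x$, between the radii $\varepsilon$ and $2\varepsilon$, that avoids $z$ and $\infty$. Choose a small $\sigma>0$ such that $L\cap B(z,3\sigma)=\emptyset$. Two circles $c,c'$ divide $L$ into a middle annulus and two *margins*.

- Let $M_1$ be the constant of Proposition 2.5 for the middle annulus.
- Let $M_2$ be the constant for the annulus with center $z$ and radii $\sigma,2\sigma$.
- In each margin, choose $M_2+1$ concentric annuli with disjoint closures, called *layers*. Let $M_3$ be the largest constant of a layer.
- Let $M_4$ bound the number of disjoint balls of radius $\sigma$ in $S^2$.

Choose an even integer $N$ with $N/2>M_1+M_4+2M_3+5$. Keep $N$ of the points $p_k$ for which $z_k\in B(z,\sigma)$.

**Columns.** By the choice of $(g_n,A_n)$, there are segments shrinking to $p_k$ whose images under $g_n$ join $B(x,\varepsilon)$ to the complement of $B(x,2\varepsilon)$. Hence there are arcs $w_{k,n}$ traversing $L$ such that
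$$g_n^{-1}w_{k,n}\longrightarrow\{p_k\}.$$
For large $n$, these arcs are disjoint and cut $L$ into $N$ closed *columns*. After extraction and renumbering, their cyclic order is $1,\dots,N$.

In the column between $w_{k,n}$ and $w_{k+1,n}$, choose an arc of $c$ and an arc of $c'$ that join these two sides through the interior of the column. They are the bottom and top sides of a quadrilateral $P_{k,n}$, whose left and right sides lie in $w_{k,n}$ and $w_{k+1,n}$.

The quadrilaterals with $k$ even are disjoint. By Proposition 2.5(2), and after another extraction, there is a set $J$ of at least $N/2-M_1$ even indices such that $P_{k,n}$ is loose for all $k\in J$ and all $n$.

**Comparison of two terms.** Fix $k\in J$. The quadrilaterals $g_n^{-1}P_{k,n}$ are loose, and their left and right sides tend to the distinct points $p_k,p_{k+1}$. By Proposition 2.5(1), no infinite subfamily is pairwise disjoint. By Ramsey's theorem, we may assume that for each $k\in J$ they intersect pairwise.

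Choose $m$ so large that $g_m(p_k)\in B(z,\sigma)$ for all $k$. Then choose $n$ so large that $e=g_mg_n^{-1}$ satisfies
$$e(w_{k,n})\subset B(z,\sigma)\quad\text{for all }k.\tag{3}$$
From now on, columns refer to this value of $n$.

For $k\in J$, the disk $e(P_{k,n})$ meets $P_{k,m}\subset L$, so it is not contained in $B(z,3\sigma)$. At most one of these disjoint disks contains the whole complement of $B(z,3\sigma)$. Each of the others has a boundary point $e(x_k)$ outside this ball. By (3), the point $x_k$ lies on $c\cup c'$, in the interior of its column.

For all but at most $M_4$ of these indices, the ball $B(e(x_k),\sigma)$ is not contained in the image of that column. Join $e(x_k)$ to a nearest point of the boundary of this image, and let $v_k$ be the preimage of the segment under $e$. Then
$$e(v_k)\cap B(z,2\sigma)=\emptyset.\tag{4}$$
By (3), the arc $v_k$ avoids all the $w_{j,n}$. It therefore joins $c\cup c'$ to $\partial L$, and contains an arc traversing a margin. By the choice of $N$, more than $M_3+1$ of the $v_k$ do so in the same margin.

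**The contradiction.** Fix a layer of this margin. Traversing subarcs of these $v_k$ cut it into sectors. The two lateral sides of a sector lie in different columns, so every arc joining them in the sector meets $\bigcup_j w_{j,n}$. By (Q), the sector contains a subarc of some $w_{j,n}$ that traverses the layer.

We obtain more than $M_3$ disjoint quadrilaterals, each with its left side in some $v_k$, its right side in some $w_{j,n}$, and its bottom and top on the two circles of the layer. By Proposition 2.5(2), one of them is loose.

Doing this in each layer of the margin gives $M_2+1$ disjoint loose quadrilaterals. By (3) and (4), their images under $e$ contradict Proposition 2.5(1). ∎

### 6.2 The convergence property

**Lemma 6.2.** *Let $(g_n)$ be a sequence in $G$ such that $(g_n^{-1})$ is not equicontinuous. After extraction, there are $y,y'\in S^2$ such that $g_n\to y$ uniformly on compact subsets of $S^2-\{y'\}$.*

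*Proof.* After extraction, there are arcs $A_n^0$, with diameters bounded below, such that $g_nA_n^0$ converges to a point $y$. We may also assume that $g_n^{-1}(y)$ converges to a point $u$, and that $g_n(S^2-B)$ converges for each ball $B$ with rational radius and center in a fixed countable dense set.

Let $W$ be the open set of points having a neighborhood on which $g_n\to y$ uniformly.

**Claim.** *For each small $\delta>0$, there is $\eta>0$ with the following property. Let $A_n$ be continua of diameter at least $\delta$, disjoint from $B(u,\delta)$, such that $A_n\to A$ and $g_nA_n\to\{y\}$. Then $B(a,\eta)\subset W$ for some $a\in A$.*

*Proof of the claim.* Apply Lemma 6.1 with $x=u$ and $\varepsilon=\delta/4$, and call its constant $\eta_0$. We may assume that $\eta_0\le\delta/4$. Put $\eta=\eta_0/10$.

For large $m$, and for $n$ large depending on $m$, we have $g_m^{-1}g_nA_n\subset B(u,\delta/4)$. Hence there is $a_{m,n}\in A_n$ such that
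$$g_nB(a_{m,n},\eta_0)\subset g_mB(u,\delta/2).$$
Let $a_m\in A$ be a cluster value of $(a_{m,n})_n$, and let $a$ be a cluster value of $(a_m)$. Choose a ball $B$ in our countable family with
$$B(a,4\eta)\subset B\subset B(a,5\eta).$$
It is disjoint from $B(u,\delta/2)$. For arbitrarily large $m,n$, it is contained in $B(a_{m,n},\eta_0)$, and then $g_nB\cap g_mB=\emptyset$.

It follows that $g_n(S^2-B)\to S^2$, since otherwise some point would belong to $g_nB$ for all large $n$. Thus the largest radius of a ball in $g_nB$ tends to zero.

Let $B'$ be the closure of $B(a,\eta)$. Apply Lemma 6.1 to $g_n^{-1}$ and the continuum $g_nB'$, with $x=a$ and $\varepsilon=2\eta$. If the diameters of $g_nB'$ were bounded below along a subsequence, the sets $g_nB$ would contain balls of a fixed radius. Hence these diameters tend to zero. Since $B'$ meets $A_n$ for large $n$, we get $g_nB'\to\{y\}$. ∎

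A continuum of diameter at least $5\delta$ contains one of diameter at least $\delta$ that avoids $B(u,\delta)$. Applying the claim to subcontinua of $A_n^0$, after a last extraction, shows that $W\ne\emptyset$. Let $W_0$ be a component of $W$, and put $X=S^2-W_0$.

Suppose that $X$ contains a continuum $Z$ with more than one point. Fix a closed disk $D\subset W_0$. For small $t>0$, the set of points at distance $t$ from $X$ separates $D$ from $Z$, so one of its components does. The diameter of this component is at least some number $5\delta$ independent of $t$, because a set much smaller than both $D$ and $Z$ cannot separate them.

Take $t$ smaller than the corresponding $\eta$. In this component, choose a continuum $A$ of diameter at least $\delta$ that avoids $B(u,\delta)$. Since $A\subset W$, the claim applies to the constant sequence $A_n=A$. It gives a ball $B(a,\eta)\subset W_0$ whose center is at distance $t<\eta$ from $X$. This is absurd.

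Thus $X$ is compact and totally disconnected. Given a small $\varepsilon>0$, cover it by the interiors of finitely many disjoint closed disks of diameter less than $\varepsilon$. For large $n$, the map $g_n$ sends the complement of these interiors into $B(y,\varepsilon)$. The connected set $g_n^{-1}(S^2-B(y,\varepsilon))$ then lies in a single disk. Letting $\varepsilon\to0$ and extracting so that these disks converge to a point $y'$ proves the lemma. ∎

### 6.3 Proof of Proposition 2.6

Consider a sequence as in the conclusion of Lemma 6.2. Suppose that $y\ne y'$. For large $n$, the element $g_n\neq1$ maps a small disk around $y$ into itself, and $g_n^{-1}$ maps a small disk around $y'$ into itself. One of these disks is a bounded subset of the plane, contrary to (B1).

Hence $y=y'$. Since $G$ fixes $\infty$, this point is $\infty$. For each compact $C\subset\mathbb R^2$, we thus have $g_nC\cap C=\emptyset$ for large $n$.

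It follows that the symmetric set $\{g\in G:gC\cap C\ne\emptyset\}$ is equicontinuous on $S^2$. By Ascoli's theorem, it is relatively compact in $\mathrm{Homeo}(S^2)$. As this holds for every $C$, the closure of $G$ is locally compact and acts properly on the plane. ∎

## 7. The circle action and its consequences

### 7.1 Proof of Theorem 2.1

The statement is clear for the trivial group. Suppose that a nontrivial group $G$ has a free action that is not circular. By Proposition 2.4, we may assume that the action is reduced. By Propositions 2.5 and 2.6, the closure $\overline G$ is locally compact and acts properly on the plane. A locally compact group acting faithfully on a connected surface is a Lie group [MZ], so $\overline G$ is a Lie group.

The group $\overline G$ is torsion-free. Indeed, by Kerékjártó's theorem [CK], a nontrivial element of finite order is conjugate to a rotation. Its fixed point has index one, so nearby elements of $G$ would be nontrivial and have fixed points.

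Consequently $\overline G$ has no nontrivial compact subgroup. Since the action is proper, $\overline G$ acts freely and its orbit maps are closed embeddings. In particular, $\dim\overline G\le2$.

If $\overline G$ is discrete, small disks are free. This is impossible in a reduced action.

If its dimension is one, its identity component is a closed normal subgroup isomorphic to $\mathbb R$. If its dimension is two, its identity component acts transitively, so $\overline G$ is connected. It is then isomorphic to $\mathbb R^2$ or to the orientation preserving affine group of the line. It again has a closed normal subgroup isomorphic to $\mathbb R$.

The orbits of this subgroup form a $G$-invariant partition of the plane into proper lines. In one of these lines, choose arcs in $\{|z|\ge n\}$ of height at least $n$, and lift them to arcs $K_n\subset E$. For fixed $f\in\widetilde G$ and large $n$, the arcs $K_n$ and $fK_n$ are either disjoint or contained in a common arc. In both cases they do not cross. By Proposition 2.2, the action is circular. This contradiction proves the first assertion.

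Now take the dynamical realization of the order on $\widetilde G$ [DNR]. It is a faithful action on $\mathbb R$ with a point $x_0$ such that $f\mapsto fx_0$ is increasing and has image unbounded in both directions.

Every element of $\widetilde G$ lies between two powers of $T$. Hence $T$ has no fixed point, and $G$ acts on the circle $\mathbb R/\langle T\rangle$. This action is faithful, because an element of $\widetilde G$ inducing the identity acts as a power of $T$. Its group of lifts is $\widetilde G$, so its Euler class is that of the planar action.

Finally, each $g\in G$ has a lift for which the orbit of $x_0$ stays between $T^{-1}x_0$ and $Tx_0$. This lift has a fixed point, and so does $g$. ∎

### 7.2 Proofs of the corollaries

*Proof of Corollary 2.7.* Apply the Milnor–Wood inequality [Woo] to the circle action given by Theorem 2.1. ∎

For the next two corollaries we use the following remark. A circle homeomorphism with a fixed point fixes the support of each of its invariant probability measures pointwise. So if the action of Theorem 2.1 preserves a probability measure, it has a global fixed point. The group then acts faithfully on a line and is left-orderable.

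*Proof of Corollary 2.8.* By Margulis [Mar], a group of circle homeomorphisms without nonabelian free subgroups preserves a probability measure. This proves (1).

If the Euler class vanishes, $G$ embeds in the left-orderable group $\widetilde G$. If each element is at bounded distance from the identity, the lifts whose angular displacement tends to zero at infinity split the extension. This proves (2).

Finally, amenable left-orderable groups are locally indicable [Mor]. ∎

*Proof of Corollary 2.9.* The group of the Weeks manifold has no faithful action on the circle [CD]. Every circle action of a lattice as in the statement has a finite orbit [Ghy]. If such a lattice acted freely on the plane, it would be left-orderable by the remark above. Deroin and Hurtado [DH] proved that it is not. ∎

*Proof of Corollary 2.10.* The fundamental group acts on the orbit space of the lifted flow, which is a plane, and preserves its orientation. A nontrivial element with a fixed point preserves a lifted orbit, whose projection is then periodic. In the absence of periodic orbits the action is free, and Theorem 2.1 applies. The last assertion follows from [CD]. ∎
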